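# The exact arithmetic condition for total convergence in Siegel's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Pérez-Marco proved that a polynomial family of holomorphic germs with fixed non-resonant linear part is linearizable for all parameters or for almost none. For every diagonalizable linear part, in every dimension, we decide which alternative is generic. All germs are linearizable if and only if the products of small divisors in Siegel's majorant grow at most exponentially. This condition is equivalent to Bruno's for saddles of $\mathbf C^2$, and it is strictly weaker in general as soon as the dimension is at least two.*

## 1) Introduction.

Theorem 1 of [PM] is a dichotomy between total convergence and general divergence. It leaves open the question of which linear parts allow divergence. Our answer is the following.

**Total convergence holds for all families exactly when Siegel's majorant converges. Cancellations between small divisors never enlarge the set of good linear parts.**

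Siegel [Si] bounded his majorant under a Diophantine condition, and Bruno [Br] did so under the condition that bears his name. In dimension one, Yoccoz [Yo] proved that Bruno's condition is necessary. Dudko, Luo and Zhang [DLZ], using [BCR], have recently extended the necessity to every non-linear polynomial in one variable.

In several variables the optimal condition has remained unknown; see [Re, §3.4] for germs and [CLGMM] for flows on tori. The counterexamples we know for diagonal linear parts come from Cremer's argument, which needs super-exponentially small divisors, or from a reduction to one variable, as in corollary 5 of [PM]. The closest work on the convergence side is that of Argentieri and Corsi [AC]. They let the loss of analyticity depend on the direction of the small divisor, and obtain a sufficient condition weaker than Bruno's for diffeomorphisms of tori. They do not prove necessity.

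### Linearization.

Let $A\in GL_n(\mathbf C)$ be diagonalizable, with eigenvalues $\lambda_1,\dots,\lambda_n$. We assume that $A$ is non-resonant:
$$\varepsilon(Q)=\min_j|\lambda^Q-\lambda_j|>0\qquad(Q\in\mathbf N^n,\ |Q|\ge2).$$
*Siegel's numbers* are defined by $\mathfrak s(\mathbf e_j)=1$ on the basis vectors and by
$$\mathfrak s(Q)=\frac1{\varepsilon(Q)}\ \max\ \mathfrak s(Q_1)\cdots\mathfrak s(Q_a).$$
The maximum is over all decompositions $Q=Q_1+\dots+Q_a$ into $a\ge2$ non-zero vectors of $\mathbf N^n$. We consider the condition
$$\sup_Q\ \frac{\log\mathfrak s(Q)}{|Q|}<+\infty.\tag{S}$$
Let $\mathcal O_2$ be the Fréchet space of entire maps $g:\mathbf C^n\to\mathbf C^n$ with $g(z)=O(z^2)$.

**Theorem 1.** *Let $A$ be as above, and let*
$$f_t(z)=Az+\sum_{|i|\le d}t^i\varphi_i(z),\qquad t\in\mathbf C^m,$$
*where the $\varphi_i=O(z^2)$ are arbitrary holomorphic germs.*

*1) If* (S) *holds, every germ with linear part $A$ is holomorphically linearizable. The linearization of $f_t$ has radius of convergence at least $C_0(1+\|t\|)^{-d}$, for some $C_0>0$.*

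*2) If* (S) *fails, then for all $g$ in a dense $G_\delta$ subset of $\mathcal O_2$, the germ $f_t+g$ is linearizable only for a pluripolar set of values of $t$.*

*In particular, all germs with linear part $A$ are linearizable if and only if* (S) *holds.*

**Remarks:**

1) Part 1 is the classical method of majorants ([Si], [Br], [Po]). The passage from one non-linearizable member to general divergence is due to Pérez-Marco, after Ilyashenko [Il]. The new result is the necessity of (S).

2) Nothing is assumed about the moduli of the eigenvalues. The proof does not use Yoccoz's theorem.

3) We do not treat Jordan blocks. The perturbation $g$ in part 2 cannot be omitted, as the constant family $f_t=A$ shows.

### Comparison with Bruno's condition.

Put $\Omega(q)=\min_{2\le|Q|\le q}\varepsilon(Q)$. Bruno's condition is
$$\sum_{k\ge1}2^{-k}\log\frac1{\Omega(2^k)}<+\infty.\tag{B}$$
It implies that all germs are linearizable [Br], hence it implies (S).

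**Theorem 2.** *Let $n=2$ and $|\lambda_1|<1<|\lambda_2|$. All germs with linear part $A$ are linearizable if and only if* (B) *holds.*

**Theorem 3.** *For each $n\ge2$ there is a non-resonant unitary $A$ which violates* (B)*, and for which all germs are linearizable.*

The example in theorem 3 borrows from [AC] the idea of turning the direction of the small divisors from one scale to the next. Those authors expected such a result for germs.

### The method.

Suppose that all germs are linearizable. Then all small perturbations defined on the unit polydisc are linearizable on one fixed small polydisc. We show that each near-resonance allows a cap to be cut off the domain of the perturbations, with almost no change in this conclusion. The small polydisc survives all the cuts, and this yields (S).

Realizing a perturbation given on a small domain by one defined on a larger domain is in the spirit of Yoccoz's inverse renormalization. Here it is done with the maximum principle in an auxiliary parameter, combined with either the Ohsawa–Takegoshi theorem or a deformation resembling Treschev's continuous averaging [Tr].

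## 2) Proof of theorem 1.

We take $A$ diagonal. The formal linearization of $f$ is the series $h=z+\sum h_Q(f)z^Q$ with $h\circ f=Ah$. We write $\mathbf D_r$ for the disc of radius $r$.

### a) Reduction to a uniform bound.

We first recall the proof of part 1. Write $f=Az+\sum f_Pz^P$, and choose $b$ with $\sum_{|P|=a}\|f_P\|\le b^{a-1}$ for all $a\ge2$, in the maximum norm. The series $k=h^{-1}$ satisfies
$$\|k_Q\|\le\frac1{\varepsilon(Q)}\sum_{a\ge2}b^{a-1}\sum_{Q_1+\dots+Q_a=Q}\|k_{Q_1}\|\cdots\|k_{Q_a}\|.$$
Hence $\|k_Q\|\le b^{|Q|-1}c_Q\,\mathfrak s(Q)$, where $c=\sum c_Qz^Q$ is the convergent solution of $c=z_1+\dots+z_n+c^2/(1-c)$ with $c(0)=0$. Under (S), both $k$ and $h$ have radius at least $\mathrm{const}/b$. For $f_t$ we can take $b=O((1+\|t\|)^d)$.

For part 2, consider the following property.

**(U)** *For all $\rho,M>0$ there is $C$ such that $\|h_Q(f)\|\le C^{|Q|}$ for all $Q$, whenever $f$ has linear part $A$ and is holomorphic and bounded by $M$ on $\mathbf D_\rho^n$.*

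**Lemma 1.** *If* (U) *fails, the conclusion of part 2 holds.*

**Proof.** Give the weight $|P|-1$ to $f_P$. Then $h_Q$ is a homogeneous polynomial of weight $|Q|-1$. Put $g^a(z)=a^{-1}g(az)$.

Suppose that one of the closed sets
$$\{g\in\mathcal O_2:\ \|h_Q(f_0+g)\|\le C^{|Q|}\text{ for all }Q\},\qquad C\in\mathbf N,$$
contains $g_0+W$, where $W$ is a ball for the supremum norm on some polydisc. By homogeneity, $h_Q(A+g)$ is the coefficient of $a^{|Q|-1}$ in $h_Q(f_0+g_0+g^a)$. Cauchy's inequality on $|a|=1$ gives $\|h_Q(A+g)\|\le C^{|Q|}$ for $g\in W$. If $A+g$ is bounded by $M$ on $\mathbf D_\rho^n$, all Taylor polynomials of $g^a$ lie in $W$ for some $a=a(\rho,M)>0$. This gives (U), a contradiction.

So $f_0+g$ is non-linearizable for a dense $G_\delta$ of maps $g$. Fix such a $g$, and argue as in [PM]. The polynomial $h_Q(f_t+g)$ has degree at most $d|Q|$ in $t$. If the linearizable parameters were not pluripolar, a bound $C^{|Q|}$ would hold on a non-pluripolar compact set. The Bernstein–Walsh inequality would then give convergence at $t=0$. ◇

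It remains to prove that **(U) implies (S)**. The family $(f_t)$ plays no further role, and we reuse the letters $t$ and $m$.

### b) Trees and convex functions.

Fix logarithms $\Lambda_j$ of the $\lambda_j$. Call $K=Q-\mathbf e_j$ *admissible* if $Q\in\mathbf N^n$ and $|Q|\ge2$, and put $|K|=|Q|-1$. Every non-zero vector of $\mathbf N^n$ is admissible. Let $\omega(K)\ne0$ be a number of least modulus in $\langle\Lambda,K\rangle+2\pi i\mathbf Z$, and put $\ell(K)=-\log|\omega(K)|$. Then
$$\log\frac1{\varepsilon(Q)}\le O(1)+\sum_j\ell^+(Q-\mathbf e_j).\tag1$$

The letter $L$ always denotes a large power of $2$. Among the $P\in\mathbf N^n$ with $1\le|P|\le L(\log_2L)^2$, we define the near-resonances of *type* $0$ and of *type* $j\in\{1,\dots,n\}$:
$$S_0(L)=\{P:\ell(P)\ge L\},\qquad S_j(L)=\{P:P_j=0,\ |P|\ge2,\ \ell(P-\mathbf e_j)\ge L\}.$$
A finite or infinite sequence $(L_i)$ is *sparse* if $L_{i+1}\ge L_i^{10}$.

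Fix a large $k_0$. Let $\mathcal E$ be the set of $k\ge k_0$ for which some admissible $K$ satisfies $|K|\le4^k$ and $2^k\le\ell(K)<2^{k+1}$. Let $k^+$ be the least element of $\mathcal E$ which is $\ge k$. For $k\ge k_0$, the definition gives
$$|K|\le4^k,\ \ \ell(K)\ge2^k\quad\Longrightarrow\quad k^+\text{ exists and }\ell(K)\ge2^{k^+}.\tag2$$

**Lemma 2.** *The numbers $2^k$, $k\in\mathcal E$, form at most $2n+2$ sparse sequences.*

**Proof.** It suffices to show that $[k,10k]$ contains at most $2n+2$ elements of $\mathcal E$. Otherwise it contains $n+2$ of them with gaps at least $2$. The corresponding vectors satisfy $|\omega(K_{i+1})|\le e^{-2^k}|\omega(K_i)|$.

Write $\omega(K_i)=\langle\Lambda,K_i\rangle+2\pi\sqrt{-1}\,l_i$. By Cramer's rule, the $n+2$ vectors $(K_i,l_i)\in\mathbf Z^{n+1}$ satisfy a non-trivial integer relation with coefficients $|c_i|\le e^{O(k)}$. Thus $\sum c_i\omega(K_i)=0$. This is impossible, since the first non-zero term dominates the sum of the others. ◇

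For $P\in\mathbf R_+^n$ put
$$I_L(P)=L^{-5}|P|+e^{L/2}|\langle\operatorname{Re}\Lambda,P\rangle|.$$

**Proposition 3.** *Suppose that for each type $j$, and each sparse sequence with $L_1$ large enough, there are constants $C,c>0$ and sublinear functions $\Delta_0=0,\Delta_1,\dots$ on $\mathbf R^n_+$ such that:*

*(i) $\Delta_i(P)\ge-C|P|$;*

*(ii) $\Delta_i\le\Delta_{i-1}+L_iI_{L_i}$ if $j=0$, and $\Delta_i\le\Delta_{i-1}$ if $j\ge1$;*

*(iii) $\Delta_i(P)\le\Delta_{i-1}(P)-cL_i$ for $P\in S_j(L_i)$.*

*Then* (S) *holds.*

**Proof.** *Step 1: packings.* Let $\mathcal X$ be a finite set whose points are labelled by basis vectors. For $Y\subset\mathcal X$, let $P(Y)$ be the sum of its labels. A *packing of type $j$* consists of finitely many families $\mathcal F_i$ with the following properties.

- The members of $\mathcal F_i$ are disjoint subsets $Y$ with $P(Y)\in S_j(L_i)$. We say that they have level $i$.
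- Each member is contained in, or disjoint from, each member of higher level.

We claim that the *weight* $\sum L_i\,\#\mathcal F_i$ is $O(\#\mathcal X)$.

Treating the maximal members separately, we may assume that $\mathcal X$ is itself a member of the highest level $i_*$. From each member of level $\ge i$, remove the members it contains whose level is lower but still $\ge i$. The resulting pieces, some possibly empty, form a partition $\pi_i$ of $\mathcal X$. Put $\pi_0=\pi_1$. Then $\pi_{i-1}$ refines $\pi_i$, we have $\mathcal F_i\subset\pi_i$, and $\pi_{i_*}=\{\mathcal X\}$.

In the vectors of the pieces, each member is added once and subtracted at most once. For type $0$ this gives
$$\sum_{Y\in\pi_i}|\langle\operatorname{Re}\Lambda,P(Y)\rangle|\le2\,\#\mathcal X\sum_{l\ge i}e^{-L_l}\le4e^{-L_i}\#\mathcal X.$$
Put $\Sigma_i=\sum_{Y\in\pi_i}\Delta_i(P(Y))$. For every type, (ii), (iii) and subadditivity give
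$$\Sigma_i\le\Sigma_{i-1}+\#\mathcal X/L_i-cL_i\,\#\mathcal F_i.$$
Since $\Sigma_0=0$ and $\Sigma_{i_*}\ge-C\,\#\mathcal X$, the claim follows.

*Step 2: trees.* Unfolding the definition of $\mathfrak s(Q)$ gives a rooted tree with $|Q|$ labelled leaves and fewer than $|Q|$ internal vertices. If $Q_a$ is the sum of the labels below the internal vertex $a$, then $\mathfrak s(Q)=\prod_a\varepsilon(Q_a)^{-1}$. By (1), it suffices to prove $\sum_a\ell^+(Q_a-\mathbf e_j)=O(|Q|)$ for each $j\ge1$.

Call $a$ *$k$-marked* if $\ell(Q_a-\mathbf e_j)\ge2^k+1$, and let $n_k$ be the number of such vertices. Our sum is at most $O(|Q|)+\sum_{k\ge k_0}2^kn_k$.

The *$k$-block* of a $k$-marked vertex $a$ is the set of leaves whose nearest $k$-marked ancestor is $a$. The $k$-blocks are disjoint. For $k'>k$, each is contained in or disjoint from each $k'$-block.

In the forest formed by the $k$-marked vertices, at least half of the vertices have at most one child. The block of such a vertex is non-empty. Its vector $P$ satisfies $\ell(P)\ge2^k$ if there is one child, and $|P|\ge2$, $\ell(P-\mathbf e_j)\ge2^k$ if there is none. Call these blocks *good* when $|P|\le k^22^k$, and let $g_k$ be the number of good $k$-blocks. By disjointness,
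$$n_k\le2g_k+\frac{2|Q|}{k^22^k}.$$
So we must bound $\sum2^kg_k$.

Among the $k$ with the same $k^+$, keep only one for which $g_k$ is largest, and give its good blocks the weight $L=2^{k^+}$. Their total weight is at least half of $\sum2^kg_k$. By (2), they satisfy $\ell(P)\ge L$ or $\ell(P-\mathbf e_j)\ge L$. By lemma 2, we may assume that the weights belong to one sparse sequence.

The blocks with $\ell(P)\ge L$ form a packing of type $0$. Among the others, those with $P_j=0$ form a packing of type $j$.

We treat the remaining blocks from the highest level downwards. From each surviving block, delete one leaf labelled $\mathbf e_j$, and discard the lower blocks containing that leaf. A block of weight $L_i$ discards a weight at most $\sum_{l<i}L_l\le L_i$. The survivors therefore keep at least half of the weight, and they form a packing of type $0$.

Step 1, applied to these three packings, ends the proof. ◇

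### c) A net of near-resonances.

From now on we assume (U) and construct the functions of proposition 3. The meaning of "$L$ large" depends only on $A$. Put
$$\alpha=\frac1{200(n+2)^2},\qquad p_r=(\log r,\dots,\log r).$$
A *region* is a non-empty closed convex polyhedron $\Delta\subset\mathbf R^n$ which is bounded above and stable under decreasing coordinates. Its support function $\Delta(P)=\sup_{p\in\Delta}\langle P,p\rangle$ is finite exactly on $\mathbf R_+^n$.

Our functions will be the support functions of regions, starting with $\Delta_0=(-\infty,0]^n$. All these regions will contain one fixed point $p_{r_*}$, which gives (i).

Suppose that $\Delta=\Delta_{i-1}$ has been constructed, and put $L=L_i$. If $S_j(L)$ is empty, we keep $\Delta_i=\Delta$. Otherwise let $\beta=(\log L)^{-3}$. Put two vectors of $S_j(L)$ in the same class if they have the same zero coordinates, and the same values of $\lfloor\beta^{-1}\log P_l\rfloor$ on the other coordinates. Choose representatives $K_1,\dots,K_m$. Then $m=O((\log L)^{4n})$.

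**Lemma 4.** *There are $o_1,\dots,o_m\in[\alpha L,2\alpha L]$ such that, at each $p\in\mathbf R^n$, an interval of length $L^{2/3}$ contains at most $n+1$ of the values*
$$\phi_l(p)=\Delta(K_l)-\langle K_l,p\rangle+o_l.$$

**Proof.** Choose the $o_l$ independently and uniformly. Given $n+2$ indices, take real $c_l$ with $\sum c_l=0$, $\sum c_lK_l=0$ and $\max|c_l|=1$. The sum $\sum c_l\phi_l$ does not depend on $p$. If the assertion fails for these indices, this sum has modulus at most $(n+2)L^{2/3}$. That event has probability $O(L^{-1/3})$, and there are at most $m^{n+2}$ choices of indices. ◇

On $\Delta$ we have $\phi_l\ge\alpha L$. We claim that, given (i) and (ii), property (iii) follows from
$$\phi_l\ge3\alpha L\ \text{ on }\Delta_i,\qquad1\le l\le m.\tag3$$
Indeed, (3) gives $\Delta_i(K_l)\le\Delta_{i-1}(K_l)-\alpha L$. Let $G$ be $\Delta_{i-1}$ or $\Delta_i$. By (ii), $G(P)\le|P|+e^L|\langle\operatorname{Re}\Lambda,P\rangle|$ for type $0$, and $G\le0$ for the other types. If $P$ and $K$ are in the same class, then $P-(1-\beta)K$ lies in $\mathbf R^n_+$ and has size $O(L/\log L)$. Using (i), we get
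$$G(P)\le(1-\beta)G(K)+G\big(P-(1-\beta)K\big)\le G(K)+o(L).$$
The same holds with $P$ and $K$ exchanged. This gives (iii) with $c=\alpha/2$.

### d) Near-resonances of type $j\ge1$.

We may take $j=n\ge2$. In this subsection the variables are $(z,x)\in\mathbf C^{n-1}\times\mathbf C$. Put
$$\mathcal L\sigma(z)=\sigma(\lambda_1z_1,\dots,\lambda_{n-1}z_{n-1})-\lambda_n\sigma(z),\qquad\|\sigma\|_r=\sum|\sigma_P|r^{|P|}.$$
For $u(z,x)=O(|z|^2)$, let $\sigma(u)=O(|z|^2)$ be the unique formal solution of $\mathcal L\sigma=u(z,\sigma)$.

We consider pseudoconvex open sets $D$ with $\mathbf D_r^{n-1}\subset D\subset\mathbf D_1^{n-1}$, and the norms
$$\|u\|^2_{D,\rho}=\int_{D\times\mathbf D_\rho}|u|^2|z|^{-2n}.$$
A holomorphic function of finite norm is $O(|z|^2)$. For a polynomial $Y(z)=O(|z|^2)$, Schwarz's lemma gives $\|Y\|_{D,\rho}\le C_r\,\rho\sup_D|Y|$.

Let $\mathcal G(D,\rho,\delta,M)$ be the statement: *$\|\sigma(u)\|_r\le M$ for all holomorphic $u$ with $\|u\|_{D,\rho}\le\delta$.* It remains true when $D$ or $\rho$ is enlarged.

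The graph of $\sigma(u)$ is the zero set of the last component of the linearization of
$$(z,x)\mapsto(\lambda_1z_1,\dots,\lambda_{n-1}z_{n-1},\ \lambda_nx+u(z,x)).$$
By (U) and the implicit function theorem, we can therefore fix $r<1$ so that $\mathcal G(\mathbf D_1^{n-1},1,1,1)$ holds.

**Theorem (Ohsawa–Takegoshi [OT]).** *Let $\mathcal U$ be a bounded pseudoconvex open set on which a coordinate $\zeta$ satisfies $|\zeta|<a$, and let $\psi$ be plurisubharmonic on $\mathcal U$. Every holomorphic $u$ on $\mathcal U\cap\{\zeta=0\}$ with $\int|u|^2e^{-\psi}<\infty$ has a holomorphic extension $U$ with*
$$\int_{\mathcal U}|U|^2e^{-\psi}\le Ca^2\int|u|^2e^{-\psi},$$
*where $C$ is an absolute constant.*

**Lemma 5.** *Assume $\mathcal G(D,\rho,\delta,M)$, and let $\rho,R\ge1$. Let $Y(z)=O(|z|^2)$ be a polynomial with $\sup_D|Y|\le R\rho$, $\|Y\|_r<1$ and $\|\mathcal LY\|_{D,\rho}\le\delta/2$. Then, for an absolute constant $C$, we have*
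$$\mathcal G\Big(D\cap\{|Y|<\rho\},\ 3R\rho,\ \frac{\delta}{CR\rho},\ M+\|Y\|_r\Big).$$

**Proof.** Let $u$ satisfy the bound in the conclusion. Apply the theorem on $D\times\mathbf D_{3R\rho}\times\mathbf D_\rho$, with variables $(z,x,w)$, coordinate $\zeta=w-Y(z)$ and weight $\psi=2n\log|z|$. We get $U$, of weighted norm at most $\delta/2$, with $U(z,x,Y(z))=u(z,x)$.

Let $\sigma_s$ be the formal solution of $\mathcal L\sigma=U(z,\sigma,Y+s\sigma)$. Its coefficients are polynomials in $s$, and $\sigma_0=\sigma(u)$. For $|s|=1$ put
$$u_s(z,x)=U(z,x-Y/s,sx)+\mathcal LY/s.$$
On $D\times\mathbf D_\rho$ we have $|x-Y/s|<3R\rho-1$. The mean value inequality on unit discs, in the second variable of $U$, gives $\|u_s\|_{D,\rho}\le\delta$.

Now $\sigma(u_s)=\sigma_s+Y/s$. Hence $\|\sigma_s\|_r\le M+\|Y\|_r$ for $|s|=1$. The partial sums of this norm are subharmonic in $s$, so the bound holds at $s=0$. ◇

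We construct $\Delta_i$ together with the corresponding Reinhardt domain $D_i$. Let $y_l$ be the multiple of $z^{K_l}$ with $|y_l|=e^{-\phi_l}$ in the coordinates $p_a=\log|z_a|$. Put $D_0=\mathbf D_1^{n-1}$ and
$$\Delta_i=\Delta_{i-1}\cap\bigcap_l\{\phi_l\ge3\alpha L\},\qquad D_i=D_{i-1}\cap\bigcap_l\{|y_l|<e^{-3\alpha L}\}.$$
Then (ii) and (3) hold. We shall show, for $M\le2$, that $\mathcal G(D_{i-1},e^{\sqrt L},e^{-\sqrt L},M)$ implies $p_r\in\Delta_i$ and $\mathcal G(D_i,e^L,e^{-L},M+1/L)$. By sparsity this closes the induction and proves (i).

We have $|y_l|\le1$ on $D_{i-1}$, and $\mathcal L$ multiplies $y_l$ by a number which is $O(e^{-L})$. Testing $\mathcal G$ on a multiple of $y_l$ gives $\|y_l\|_r\le e^{-L/2}$. In particular $p_r\in\Delta_i$.

Put $Z_a=\sum_{l=1}^m l^ay_l$ and $R=Le^{4\alpha L}$. Apply lemma 5 successively for $a=0,\dots,n$, with
$$\rho=(3R)^ae^{\sqrt L},\qquad Y=\rho\,e^{4\alpha L}Z_a.$$
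By the choice of $\alpha$, throughout these steps we have
$$\rho\le e^{L/100},\qquad\delta\ge e^{-L/40},\qquad\|\mathcal LY\|_{D,\rho}\le e^{-L/2},\qquad\|Y\|_r\le e^{-L/4}.$$
So the lemma applies, and gives $\mathcal G(D^*,e^L,e^{-L},M+1/L)$ for $D^*=D_{i-1}\cap\bigcap_a\{|Z_a|<e^{-4\alpha L}\}$.

It remains to check that $D^*\subset D_i$. At a point of $D^*$ with non-zero coordinates, let $|y_{l_0}|$ be the largest of the $|y_l|$. By lemma 4, at most $n$ other indices satisfy $|y_l|\ge e^{-L^{2/3}}|y_{l_0}|$. Let $\pi$ be the Lagrange polynomial equal to $1$ at $l_0$ and to $0$ at these indices. Then $\sum\pi(l)y_l$ is a combination of the $Z_a$, and
$$|y_{l_0}|\le(m+1)^ne^{-4\alpha L}+m^{n+1}e^{-L^{2/3}}|y_{l_0}|.$$
So $\max_l|y_l|\le\frac12e^{-3\alpha L}$ at this point, and by continuity on all of $D^*$. This settles the types $j\ge1$.

### e) Near-resonances of type 0: one cut.

We return to $z\in\mathbf C^n$ and use the periodic vector fields $\dot z_j=(\Lambda_j+u(t,z))z_j$, with $u$ scalar.

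For $\nu=(P,k)\in(\mathbf N^n\setminus\{0\})\times\mathbf Z$ put
$$\chi_\nu=z^Pe^{2\pi ikt},\qquad\gamma_\nu=\langle\Lambda,P\rangle+2\pi ik\ne0.$$
We call $P$ the exponent and $|P|$ the degree of this monomial. All series $u=\sum u_\nu\chi_\nu$ below are formal, with finitely many terms of each degree. Define the derivations $\mathcal D\chi_\nu=\gamma_\nu\chi_\nu$ and $E\chi_\nu=|P|\chi_\nu$, and put
$$[u,w]=uEw-wEu,\qquad\|u\|_\Delta=\sum|u_\nu|e^{\Delta(P)},\qquad\|u\|_r=\sum|u_\nu|r^{|P|}.$$
Both norms are submultiplicative. For a monomial $y=c\chi_\nu$, we regard $|y|=|c|e^{\langle P,p\rangle}$ as a function of $p\in\mathbf R^n$.

Let $v(u)$ be the unique formal solution of
$$\mathcal Dv+u(1+Ev)=0.\tag4$$

**Lemma 6.** *There is $r_0\in(0,1)$ such that $\|u\|_{\Delta_0}\le1$ implies $\|v(u)\|_{r_0}\le1$.*

**Proof.** The terms of $v$ up to a given degree depend only on those of $u$ up to that degree. So we may take $u$ to be a finite sum. The flow from time $t$ to time $t+1$ has linear part $A$ and is uniformly bounded on a fixed polydisc. By (4), its linearization is $ze^{v(t,z)}$.

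By (U), $v$ is uniformly bounded on a fixed polydisc for real $t$. By (4), so is $\partial_tv$ on a smaller one. Cauchy's estimates and Parseval's identity give $\sum_k|v_{P,k}|\le C^{|P|}$. ◇

**Lemma 7.** *Let $u_T$ and $V_T$, $0\le T\le1$, have $C^1$ coefficients, finitely many in each degree. Assume that $\dot u=\mathcal DV+[u,V]$ and $\|V_T\|_r\le\beta$. Then*
$$\|v(u_1)\|_{re^{-\beta}}\le\|v(u_0)\|_r+\beta.$$

**Proof.** Put $v=v(u_T)$ and $G=1+Ev$. Applying $\partial_T$ and $E$ to (4), we get
$$(\mathcal D+uE)\dot v=-\dot uG,\qquad(\mathcal D+uE)G=-(Eu)G.$$
Thus $(\mathcal D+uE)(\dot v+VG)=0$. This operator is injective on series without terms of degree zero, so $\dot v=-V(1+Ev)$. Truncate $v$ at any degree. The derivative of $\|v\|_{re^{-\beta T}}$ is then at most $\beta(1+\|Ev\|)-\beta\|Ev\|=\beta$, almost everywhere. ◇

In the rest of this section we put
$$R=e^{(n+2)\sqrt L},\qquad\beta=e^{-L/2},\qquad I=L^{-5}(1,\dots,1)+[-e^{L/2},e^{L/2}]\operatorname{Re}\Lambda.$$
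The segment $I$ has support function $I(P)=I_L(P)$. If $\Gamma$ is a region, then $\Gamma+I$ is a region containing it.

**Lemma 8.** *Let $\Gamma$ be a region containing $p_r$. Let $y$ be a monomial of degree $N$, let $X=y/N$, and let $B$ be a finite sum of monomials. Let $e^{-L/2}\le\kappa\le1$ and $0<\delta\le e^{-L}$. Assume that $y$ and the monomials of $B$ have degree at most $L^2/2$ and satisfy $|\gamma|\le e^{-3L/4}$, and that*
$$\|y\|_\Gamma\le R,\qquad\|y\|_r\le1/R,\qquad\|yB\|_\Gamma\le\kappa R^{-6}.$$
*Assume that $\|v(B+s\kappa X+u)\|_r\le M$ for all $|s|=1$ and all $u$ of valuation $\ge L^2$ with $\|u\|_\Gamma\le\delta$.*

*Put $\Gamma'=(\Gamma+I)\cap\{|y|\le6\}$. Then $\Gamma'$ is a region containing $p_r$, and*
$$\|v(B+u)\|_{re^{-\beta}}\le M+\beta$$
*for all $u$ of valuation $\ge L^2$ with $\|u\|_{\Gamma'}\le\delta e^{-L^3}$.*

**Proof.** The assertion on $\Gamma'$ is clear, and we may take $u$ to be a finite sum. Let $K$ be the exponent of $y$, let $c$ be its coefficient, and write $\mathcal Dy=\omega y$. For $|P|\ge L^2$ put
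$$q_\nu=|P|/N-1\ge1,\qquad\chi_\nu(\tau)=\chi_\nu\,(1-\tau y)^{-q_\nu}.$$
This notation extends linearly to multiples of $\chi_\nu$. Geometrically, $\chi_\nu(\tau)E$ is the pull-back of the field $\chi_\nu E$ by the flow of $XE$.

*Step 1: replacing $u$ by a superposition of the $\chi_\nu(\tau)$.* Let $w$ be a monomial of $u$, with exponent $Q$. By duality in linear programming, there is a real $a^*\ge0$ with $Q-a^*K\in\mathbf R_+^n$ and
$$\Gamma'(Q)=(\Gamma+I)(Q-a^*K)+a^*\log(6/|c|).$$
Put $a=\max(0,\lfloor a^*\rfloor-L^2)$ and write $w=b\,y^a\chi_\nu$. The exponent $P=Q-aK$ satisfies $|P|\ge L^2$. Since $\|y\|_{\Gamma+I}\le2R$ and $a^*-a\le L^2+1$, subadditivity gives
$$6^a|b|\,e^{\Gamma(P)+I(P)}\le R^{L^2+1}\|w\|_{\Gamma'}.\tag5$$

There is a measure $\varpi$ on $[0,1]$, of total variation at most $6^a$, such that
$$\int(1-\theta x)^{-q_\nu}\,d\varpi(\theta)=x^a+O(x^{a+1}).$$
For $a=0$, take the Dirac mass at $0$. For $a\ge1$, put the masses $(-1)^{a-l}\binom al$ at the points $l/a$ and normalize. Before normalization, the variation is $2^a$, the moments of order less than $a$ vanish, and the moment of order $a$ is $a!/a^a\ge e^{-a}$. Moreover the coefficient of $x^a$ in $(1-x)^{-q_\nu}$ is at least $1$.

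Replace each $w$ by
$$b\,s^{-a}\chi_\nu\int(1-\theta sy)^{-q_\nu}\,d\varpi(\theta),$$
and call the sum $u^s$. Its coefficients are polynomials in $s$, and $u^0=u$. By the maximum principle it suffices to prove
$$\|v(B+s\kappa X+u^s)\|_{re^{-\beta}}\le M+\beta\qquad\text{for }|s|=1.$$
The hypotheses are unchanged when $y$ is replaced by $sy$, so we take $s=1$.

For a family $\mu=(\mu_\nu)_{|P|\ge L^2}$ of complex measures on $[0,1]$, write
$$\langle\mu\rangle_T=\sum_\nu\int\chi_\nu(T\theta)\,d\mu_\nu(\theta).$$
By (5), we have $u^1=\langle\mu(1)\rangle_1$ for a finite family $\mu(1)$ with
$$\sum\|\mu_\nu(1)\|\,e^{\Gamma(P)+I(P)}\le\delta R^{-2}.\tag6$$
We shall decrease $T$ from $1$ to $0$ by a conjugacy.

*Step 2: identities.* Write $q=q_\nu$ and $q'=q_{\nu'}$. Let $\xi$ be a monomial of $B$, with exponent $J$. Direct computation gives
$$\partial_\tau\chi_\nu(\tau)=[X,\chi_\nu(\tau)]=q\,(y\chi_\nu)(\tau),\tag7$$
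$$\mathcal D\chi_\nu(\tau)=\gamma_\nu\chi_\nu(\tau)+\omega\tau q\,(y\chi_\nu)(\tau),\tag8$$
$$[\chi_\nu(\tau),\chi_{\nu'}(\tau')]=\chi_\nu(\tau)\chi_{\nu'}(\tau')\Big(\frac{Nq'}{1-\tau'y}-\frac{Nq}{1-\tau y}\Big),\tag9$$
$$[\xi,\chi_\nu(\tau)]=(|P|-|J|)\,\xi\chi_\nu(1-\tau y)^{-q}+Nq\tau\,\xi y\chi_\nu(1-\tau y)^{-q-1}.\tag{10}$$

We also use the classical Dirichlet–Feynman formula. If $a,a'>0$ and the random variable $x\in[0,1]$ has the Beta distribution with parameters $(a,a')$, then
$$(1-\tau y)^{-a}(1-\tau'y)^{-a'}=\mathbf E\,\big(1-(x\tau+(1-x)\tau')y\big)^{-a-a'}.$$
It is checked by expanding both sides in powers of $y$.

Take $\tau=T\theta$ and $\tau'=T\theta'$. Since $q_{\nu+\nu'}=q+q'+1$, the formula writes (9) as an integral of $\chi_{\nu+\nu'}(T\,\cdot)$ against a measure on $[0,1]$ of variation at most $|P|+|P'|$. Used with $\tau'=0$ and $a'=|J|/N$, it writes the two terms of (10) as integrals of $(\xi\chi_\nu)(T\,\cdot)$ and $(\xi y\chi_\nu)(T\,\cdot)$ against measures of variation at most $|P|$. All these measures are weakly continuous in $\theta,\theta'$. They depend on $T$ only through the scalar factor $\tau$ in (10).

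*Step 3: a weighted norm.* Let
$$\mathcal C=\{P:\ \|Bz^P\|_\Gamma\le\kappa R^{-3}\|z^P\|_\Gamma\}.$$
Put $\vartheta(P)=R^{-2}$ on $\mathcal C$ and $\vartheta(P)=1$ elsewhere. Let $|\cdot|_T$ be the $\ell^1$ norm with weights
$$|\chi_\nu|_T=\vartheta(P)\,e^{\Gamma(P)+TI(P)}.$$
Note that $I(K)$ and $I(J)$ are at most $L^{-3}$. For $P\in\mathcal C$ we therefore have
$$|B\chi_\nu|_T+|yB\chi_\nu|_T+|\omega y\chi_\nu|_T\le2\big(\kappa R^{-1}+\kappa R^{-4}+|\omega|R^3\big)|\chi_\nu|_T\le\frac{4\kappa}R|\chi_\nu|_T.\tag{11}$$
For $P\notin\mathcal C$ we have
$$|y\chi_\nu|_T\le\frac2R|\chi_\nu|_T.\tag{12}$$
If $P+K\in\mathcal C$, this comes from the factor $\vartheta$ and the bound $\|y\|_\Gamma\le R$. If $P+K\notin\mathcal C$, it comes from
$$\kappa R^{-3}\|yz^P\|_\Gamma<\|Byz^P\|_\Gamma\le\kappa R^{-6}\|z^P\|_\Gamma.$$
Finally, $|\chi_{\nu+\nu'}|_T\le R^4|\chi_\nu|_T|\chi_{\nu'}|_T$.

*Step 4: the deformation.* Split $\mu=\mu'+\mu''$, where $\mu'$ consists of the components with $P\in\mathcal C$. We look for $\mu(T)$ such that
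$$U=\langle\mu\rangle_T,\qquad V=\kappa^{-1}\langle\theta\mu'\rangle_T$$
satisfy
$$\dot U=\mathcal DV+[B+\kappa X+U,V].\tag{13}$$
By (7), $\dot U=\langle\dot\mu\rangle_T+[X,\langle\theta\mu\rangle_T]$. So (13) is equivalent to
$$\langle\dot\mu\rangle_T=\mathcal DV+[B+U,V]-[X,\langle\theta\mu''\rangle_T].$$
Step 2 represents the right-hand side by measures. It is thus enough to solve
$$\dot\mu_\nu=\kappa^{-1}\gamma_\nu\,\theta\mu'_\nu+\Phi_\nu(T,\mu),$$
where $\Phi$ collects all the terms except the first term of (8).

Each $\Phi_\nu$ is continuous for the variation norm, and involves only components of degree less than $|P|$. The system is therefore solved degree by degree, from the data $\mu(1)$. The solution is $C^1$ on $[0,1]$, with finitely many components in each degree.

Truncate at any degree, and put
$$\mathcal N=\sum\|\mu_\nu\|\,|\chi_\nu|_T,\qquad\mathcal N_1=\sum|P|\,\|\mu_\nu\|\,|\chi_\nu|_T.$$
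By steps 2 and 3, with the same truncation,
$$\sum\|\Phi_\nu\|\,|\chi_\nu|_T\le\Big(\frac4R+\frac{2R^4}\kappa\mathcal N\Big)\mathcal N_1.$$
Duhamel's formula gives, almost everywhere,
$$\Big|\frac d{dT}\|\mu_\nu\|\Big|\le\kappa^{-1}|\operatorname{Re}\gamma_\nu|\,\|\mu_\nu\|+\|\Phi_\nu\|.$$
The logarithmic derivative of $|\chi_\nu|_T$ is $I(P)\ge L^{-5}|P|+\kappa^{-1}|\operatorname{Re}\gamma_\nu|$. Hence
$$\frac{d\mathcal N}{dT}\ge\Big(L^{-5}-\frac4R-\frac{2R^4}\kappa\mathcal N\Big)\mathcal N_1.$$
The factor in parentheses is positive as long as $\mathcal N\le e^{-L}$. Going backwards from (6), we obtain $\mathcal N(T)\le\delta R^{-2}$ on $[0,1]$. Removing the truncation,
$$\sum\|\mu_\nu(T)\|\,e^{\Gamma(P)+TI(P)}\le\delta.$$

At $T=0$ this gives $\|U_0\|_\Gamma\le\delta$, and $U_0$ has valuation $\ge L^2$. So $\|v(B+\kappa X+U_0)\|_r\le M$ by hypothesis. Moreover
$$\|\chi_\nu(T\theta)\|_r\le r^{|P|}(1-T/R)^{-|P|}\le e^{\Gamma(P)+TI(P)},$$
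so $\|V\|_r\le\delta/\kappa\le\beta$. Since $U_1=u^1$, lemma 7 applied to (13) ends the proof. ◇

### f) Near-resonances of type 0: all the cuts.

Let $\mathcal H(\Delta,\delta,q;r,M)$ be the statement: *$p_r\in\Delta$, and $\|v(u)\|_r\le M$ for all $u$ of valuation $\ge q$ with $\|u\|_\Delta\le\delta$.* Lemma 6 gives $\mathcal H(\Delta_0,1,1;r_0,1)$.

With the notation of c), assume $\mathcal H(\Delta,e^{-L/10},\sqrt L;r,M)$, where $M\le2$. We construct a region $\Delta_i$ satisfying (ii), (3) and
$$\mathcal H(\Delta_i,e^{-L^5},L^2;\ re^{-1/L},\ M+1/L).\tag{14}$$
By sparsity the induction then continues, and (i) holds with $r_*=r_0/2$.

Lemma 8 requires that two cuts either have a small product $|yy'|$ or have very different values of $\kappa$. To need only few values of $\kappa$, we also cut along sums of the $K_l$. This is the familiar truncation of all the faces of a simple polytope.

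*The list of cuts.* Choose $\nu_l$ with exponent $K_l$ and $|\gamma_{\nu_l}|\le e^{-L}$. For $F\subset\{1,\dots,m\}$ put
$$\phi_F=\sum_{l\in F}\phi_l-5|F|^2\log R.$$
For $1\le a\le\lceil3\alpha\sqrt L\rceil$ and $1\le|F|\le n+1$, let $y_{a,F}$ be the positive multiple of $\prod_{l\in F}\chi_{\nu_l}$ such that
$$\log|y_{a,F}|=\log6+|F|a\sqrt L-\phi_F.$$
There are at most $L$ such monomials. They have degree at most $L^2/2$, and $|\gamma|\le(n+1)e^{-L}$.

A *round* consists of the monomials with given $(a,|F|)$. Order the rounds lexicographically, and list the monomials as $y_1,y_2,\dots$ in a compatible order. If $y_b$ is in the $k$-th round, put $\kappa_b=e^{-L/4}R^{-10k}$. By the choice of $\alpha$, we have $\kappa_b\ge e^{-L/2}$. Define
$$\Gamma_0=\Delta,\qquad\Gamma_b=(\Gamma_{b-1}+I)\cap\{|y_b|\le6\},\qquad B_b=\sum_{b'>b}s_{b'}\kappa_{b'}\frac{y_{b'}}{\deg y_{b'}},$$
where the $s_{b'}$ are arbitrary numbers of modulus one. Let $\Delta_i$ be the last $\Gamma_b$. It satisfies (ii).

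*Interaction of the cuts.* All the additions of $I$ together lower each $\phi_G$, for $|G|\le n+1$, by at most $1$. In particular, the cuts with the last value of $a$ and $|F|=1$ give (3).

Let $y_b=y_{a,F}$. We claim that
$$\phi_G\ge|G|(a-1)\sqrt L-1\quad\text{on }\Gamma_{b-1},\qquad|G|\le2n+2.\tag{15}$$
For $|G|\le n+1$ this follows from the earlier cuts or, when $a=1$, from $\phi_l\ge\alpha L$ on $\Delta$. In particular every $\phi_l$ is at least $(a-1)\sqrt L$. If $|G|\ge n+2$, lemma 4 shows that one of the $\phi_l$ with $l\in G$ exceeds this value by $L^{2/3}$. This compensates the term $5|G|^2\log R=O(\sqrt L)$, and proves (15).

By (15), $\|y_b\|_{\Gamma_{b-1}}\le R$. If $y_{b'}$ comes $k\ge1$ rounds later, then $\|y_{b'}\|_{\Gamma_{b-1}}\le R^{k+1}$, and so
$$\kappa_{b'}\|y_by_{b'}\|_{\Gamma_{b-1}}\le\kappa_bR^{-7}.$$
If $y_{b'}=y_{a,G}$ is another monomial of the same round, then
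$$\phi_F+\phi_G\ge\phi_{F\cup G}+\phi_{F\cap G}+10\log R,$$
and (15) gives $\|y_by_{b'}\|_{\Gamma_{b-1}}\le R^{-8}$. Summing over $b'>b$,
$$\|y_bB_b\|_{\Gamma_{b-1}}\le\kappa_bR^{-6}.$$

*Performing the cuts.* If $u$ is a monomial, the lowest term of $v(u)$ is $-u/\gamma$. Lemma 6 therefore gives $r_0^{|K_l|}\le e^{-L}$, so all the $y_b$ have degree at least $\sqrt L$. Also $\|y_b\|_\Delta\le e^{L/100}$. Testing our hypothesis $\mathcal H$ on a multiple of $y_b$ gives
$$\|y_b\|_r\le2(n+1)e^{-L}e^{L/10}\|y_b\|_\Delta\le1/R.$$
Finally $\|B_0\|_\Delta\le e^{-L/5}$. So $\|v(B_0+u)\|_r\le M$ for all choices of the phases, whenever $u$ has valuation $\ge L^2$ and $\|u\|_\Delta\le e^{-L}$.

We can now apply lemma 8 for $b=1,2,\dots$, with $(\Gamma,y,B,\kappa)=(\Gamma_{b-1},y_b,B_b,\kappa_b)$. Each conclusion holds for all the remaining phases, so it supplies the next hypothesis. After at most $L$ applications we have $B=0$ and $\delta\ge e^{-L-L^4}$. The total change in $\log r$ and in $M$ is at most $L\beta\le1/L$. This proves (14).

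The hypotheses of proposition 3 now hold for all types. Thus (U) implies (S), and theorem 1 follows from lemma 1. ◇

## 3) Proof of the other theorems.

### a) Saddles and theorem 2.

Assume that (S) holds and (B) fails. Let $q_k$ be the least $|K|$ among the admissible $K$ with $\ell(K)\ge2^k$, or $+\infty$ if there is none. The sum in (B) is at most $O(1)+O(\sum2^k/q_k)$, so $\sum2^k/q_k$ diverges.

It still diverges when restricted to the $k$ with $q_k\le k^22^k$. For these $k$, (2) gives $q_{k^+}=q_k$. By lemma 2 we obtain a sparse sequence $(L_i)$ and vectors $Q_i$ with
$$|Q_i|\le L_i^2,\qquad\log\frac1{\varepsilon(Q_i)}\ge\frac{L_i}2,\qquad\sum\frac{L_i}{|Q_i|}=+\infty.$$
Since $\mathfrak s\ge1/\varepsilon$, condition (S) gives $L_i=O(|Q_i|)$. Hence $|Q_{i+1}|\ge|Q_i|^2$ for large $i$.

The numbers $\langle\operatorname{Re}\Lambda,Q_i\rangle$ are bounded. So the $Q_i$ stay at bounded distance from one ray in the open positive quadrant. There are thus integers $a_i$ with $Q_{i+1}-a_iQ_i\in\mathbf N^2$ and
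$$a_i|Q_i|=|Q_{i+1}|\big(1-O(1/|Q_i|)\big).$$
By definition, $\mathfrak s(Q_{i+1})\ge\mathfrak s(Q_i)^{a_i}/\varepsilon(Q_{i+1})$. The bounded sequence $x_i=|Q_i|^{-1}\log\mathfrak s(Q_i)$ therefore satisfies
$$x_{i+1}\ge x_i+\frac{L_{i+1}}{2|Q_{i+1}|}-O(1/|Q_i|).$$
This is a contradiction. So (S) implies (B), and theorem 1 concludes the proof. ◇

### b) Turning directions and theorem 3.

Enumerate lexicographically the pairs of integers $(g,a)$ with $1\le a<g$. For the $i$-th pair put $b_i=g^{-2}$, so that $\sum b_i=+\infty$.

We shall choose primitive vectors $K_i\in\mathbf N^n$ with $|K_{i+1}|>4|K_i|^2$ and $b_i|K_i|\ge10$, such that the first coordinate of $K_i/|K_i|$ is within $1/(4g)$ of $a/g$. Put $\epsilon_i=e^{-b_i|K_i|}$. On $\mathbf Z^n\setminus\{0\}$ define $\psi(lK_i)=\epsilon_i/(10l^2)$, and $\psi(K)=c\|K\|^{-2n}$ for all other $K$, with $c>0$ small. We want $\xi\in\mathbf T^n$ such that
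$$\operatorname{dist}(\langle K_i,\xi\rangle,\mathbf Z)\le\epsilon_i\ \text{ for all }i,\qquad\operatorname{dist}(\langle K,\xi\rangle,\mathbf Z)\ge\psi(K)\ \text{ for all }K\ne0.\tag{16}$$

Let $G_i$ be the compact set defined by (16) when only $K_1,\dots,K_i$ have been chosen. The set $G_0$ has positive measure. Suppose that $G_i$ has measure $3\eta>0$. Keep finitely many of its defining conditions, including the upper bounds, so that the remaining ones exclude sets of total measure less than $\eta$. The conditions kept define a Jordan measurable set $O\supset G_i$.

Condition the Haar measure on the event that $\langle K_{i+1},\xi\rangle$ satisfies the requirements (16) for $K_{i+1}$ and its multiples. This event has measure at least $\epsilon_{i+1}$. The Fourier coefficients of the conditional measure are supported on $\mathbf ZK_{i+1}$. So $O$ has conditional measure greater than $2\eta$ when $K_{i+1}$ is large, while $\langle K,\xi\rangle$ remains uniformly distributed for $K\notin\mathbf ZK_{i+1}$. Hence $G_{i+1}$ has positive measure.

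Any limit point $\xi$ of a sequence $\xi^i\in G_i$ satisfies (16). Put $\lambda_j=e^{2\pi\sqrt{-1}\,\xi_j}$. These eigenvalues are non-resonant. Each $K_i$ contributes at least $b_i/4$ to the sum in (B), so (B) fails.

We verify the hypotheses of proposition 3. For large $L$, (16) shows that $S_j(L)$ is empty when $j\ge1$. It also shows that every element of $S_0(L)$ is a multiple of some $K_i$ with $L/2\le b_i|K_i|$ and $|K_i|\le L^2$. This index $i$ is determined by $L$, and it increases strictly along a sparse sequence.

Let $\zeta:\mathbf R\to[0,1]$ be smooth, equal to $1$ on $[-\frac14,\frac14]$, and supported in $(-\frac12,\frac12)$. Take $C\ge\max|\zeta''|$. For the $i$-th pair $(g,a)$ put
$$w_i(\theta)=C\theta(1-\theta)+\sum_{2\le g'<g}\frac1{g'^2}+\frac1{g^2}\sum_{1\le a'\le a}\zeta(g\theta-a'),\qquad w_0=0.$$
These functions are concave on $[0,1]$, uniformly bounded, and non-decreasing in $i$. Moreover $w_i\ge w_{i-1}+b_i$ within $1/(4g)$ of $a/g$.

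To a term $L$ of a sparse sequence, with index $i$, associate the sublinear function $P\mapsto-|P|\,w_i(P_1/|P|)$. When $S_0(L)$ is empty, repeat the preceding function. These functions satisfy (i), (ii) and (iii), with $c=1/2$. So (S) holds, and all germs are linearizable by theorem 1. ◇
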